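\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[proposition]{Remark}
\newtheorem{question}{Question}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\IC}{\mathcal{IC}}
\newcommand{\D}{\mathsf D}
\newcommand{\Lie}{\mathsf L}
\newcommand{\G}{\mathcal G}
\newcommand{\Hg}{\mathcal H_g}
\newcommand{\W}{\mathcal W}
\newcommand{\ld}{\operatorname{ld}}

\begin{document}

\title{Homology cylinders modulo claspers with two loops}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Levine compared the Goussarov--Habiro and Johnson filtrations of homology cylinders up to homology bordism, a relation which kills every clasper with a loop. We keep the claspers with one loop and kill only those with at least two. We show that the resulting quotient is classified, in every degree, by the action on nilpotent quotients of the surface group, the Birman--Craggs homomorphisms and the non-commutative Reidemeister torsion.

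We also compute its associated graded group over the integers, and prove the Goussarov--Habiro conjecture for it.
\end{abstract}

\keywords{Homology cylinder, clasper, finite-type invariant, Reidemeister torsion}
\maketitle

\section{Introduction}

Goussarov \cite{Go} and Habiro \cite{H} call two $3$-manifolds \emph{$Y_k$-equivalent} if they are related by surgeries on claspers with $k$ nodes. A basic problem of their theory is to classify homology cylinders over a surface up to this relation. Claspers can be sorted by their number of loops, and so the problem can be approached one loop at a time.

The first step was taken by Levine \cite{L1}. He showed that a clasper with a loop does not change the homology bordism class. His main theorem compares what remains, the trees, with Johnson's filtration. The isomorphism asserted there holds rationally but needs a correction at the prime $2$ \cite{L2}. Conant, Schneiderman and Teichner \cite{CST1,CST2} determined the integral graded groups, except for an unknown $2$-group in degrees $4n+1$.

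Less is known if one does not pass to homology bordism. Massuyeau and Meilhan \cite{MM1,MM2} classified homology cylinders up to $Y_2$- and $Y_3$-equivalence. Nozaki, Sato and Suzuki computed further graded groups of low degree \cite{NSS1,NSS2}. In \cite{NSS2} they found all relations among one-loop graphs modulo a particular family of two-loop graphs. In \cite{NSS3} they introduced a non-commutative torsion which sees one loop but not two. Faes, Massuyeau and Sato \cite{FMS} have recently given a criterion for $Y_4$-equivalence in terms of classical invariants, and lower bounds for the $2$-torsion in all odd degrees.

In this paper we carry out the second step in all degrees. We replace homology bordism by the finer relation generated by claspers with \emph{at least two} loops. We will see that, modulo this relation, $Y_k$-equivalence is decided by Levine's two invariants together with the torsion, each truncated at a precise degree (Theorem~\ref{th.main}). This is an exact geometric description of what these classical invariants detect. It gives the integral graded groups, in which new relations among one-loop graphs appear from degree $7$ on (Theorem~\ref{th.graded}). It also shows that the Goussarov--Habiro conjecture, that finite-type invariants of degree less than $k$ decide $Y_k$-equivalence, holds for all $k$ modulo two-loop claspers (Theorem~\ref{th.fti}). On killing the one-loop claspers as well, we recover the integral form of Levine's theorem. We do not determine the contribution of claspers with two or more loops.

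The proof has three parts. Spin bordism over free nilpotent groups, in the manner of Cochran--Gerges--Orr \cite{CGO} and Igusa--Orr \cite{IO}, reduces the problem to surgery on null-homotopic links. Such a link has an equivariant linking matrix, as in \cite{GL,GK}, and a computation with cyclic words shows that the torsion is the only obstruction to making this matrix standard. Finally, a link with the standard matrix is undone by two-loop claspers.

\section{Homology cylinders}

\subsection{Preliminaries}

Let $\Sigma$ be a compact oriented surface of genus $g\ge1$ with one boundary component, and put $N=\Sigma\times[0,1]$. Let $F=\pi_1(\Sigma)$, with basis $x_1,\dots,x_{2g}$ and lower central series $F=F_1\supset F_2\supset\cdots$, and let $H=H_1(\Sigma)$. We write $\IC$ for the monoid of homology cylinders over $\Sigma$ which act trivially on $H$. In the product $MM'$ the factor $M'$ is on top.

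A \emph{clasper} is a connected graph clasper with at least one node, and its \emph{degree} is the number of nodes. It is a \emph{two-loop clasper} if its graph has first Betti number at least $2$. A \emph{forest} is a disjoint union of tree claspers. Surgery on $G\subset M$ gives $M_G$. We write $\sim_k$ for $Y_k$-equivalence, generated by claspers of degree $\ge k$, and $Y_k=\{M\in\IC: M\sim_kN\}$. Then $Y_1=\IC$.

We use the following standard facts; see \cite{H,GGP,HM} and the appendices of \cite{Oh,MM2}.

\begin{itemize}
\item[(C1)] An edge may be cut by inserting a \emph{Hopf pair}, that is, two leaves forming a small $0$-framed Hopf link. A clasper may be deleted if it has a \emph{trivial} leaf, that is, a $0$-framed leaf bounding a disk whose interior misses all claspers.

\item[(C2)] A rooted branch of a tree may be replaced by a single leaf, its \emph{commutator knot}. This knot lies in a neighborhood of the branch and represents the iterated commutator of its leaves. It is $0$-framed, and it is unknotted if one of those leaves is trivial. If the root leaf of a tree is a meridian of a framed knot, surgery on the tree band-sums that knot with the commutator knot of the rest of the tree.

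\item[(C3)] Let $T$ be a tree of degree $d$. Sliding an edge along a framed knot preserves the result of surgery up to $\sim_{d+1}$. So does \emph{splitting} a leaf $\ell$ which is a framed band sum of $\ell_1$ and $\ell_2$; this replaces $T$ by two copies $T_1,T_2$, where $T_i$ has $\ell_i$ in place of $\ell$. A crossing change between $T$ and another tree of degree $d'$ preserves the result up to $\sim_{d+d'}$.

\item[(C4)] Let $S$ be $\Sigma$ or a disk with holes. Modulo $\sim_k$, the homology cylinders over $S$ which are $Y_1$-equivalent to the product form a group, in which $[Y_d,Y_e]\subset Y_{d+e}$. For $d\ge2$, surgery defines an epimorphism onto $Y_d/Y_{d+1}$ from the group of connected unitrivalent graphs of degree $d$, with legs labeled by a standard basis of $H_1(S)$, modulo AS and IHX. For a disk with holes, the leaves are horizontal curves parallel to the holes.
\end{itemize}

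As in \cite{L1}, let $\eta_k\colon\IC\to\operatorname{Aut}(F/F_{k+1})$ be the action on the nilpotent quotient. Let $\Lie_*$ be the free Lie ring on $H$, and let $\D_k$ be the kernel of the bracket $H\otimes\Lie_{k+1}\to\Lie_{k+2}$. The Johnson homomorphism $J_k\colon\ker\eta_k\to\D_k$ has kernel $\ker\eta_{k+1}$. Let $\beta$ be the collection of Birman--Craggs homomorphisms. The map $\eta_k$ is invariant under $\sim_k$, and $\beta$ under $\sim_2$. Both are invariant under homology bordism, and hence under surgery on claspers with a loop \cite[Theorem~2]{L1}. By \cite{MM1},
\[
Y_2=\ker\eta_2\cap\ker\beta .
\]

For $k\ge2$ the subgroup $\D_k^t=J_k(Y_k)$ is the image of the group $\mathcal A_k^t$ of labeled trees of degree $k$. We need two results about it.

\begin{itemize}
\item[(J1)] For $k=2n$ the map $\mathcal A_k^t\to\D_k$ is injective with cokernel $\Lie_{n+1}\otimes\Z/2$. For odd $k\ge3$ it is onto and its kernel has exponent $2$ \cite{L2,L3,CST1}.

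\item[(J2)] For $n\ge2$, $J_{2n}$ maps $Y_{2n-1}\cap\ker\eta_{2n}$ onto $\D_{2n}/\D_{2n}^t$. This is the surjectivity of the higher-order Sato--Levine invariant \cite[Theorem~6 and its proof]{CST2}; see also \cite{NSS1}.
\end{itemize}

Correcting one Johnson homomorphism at a time, we deduce that
\begin{equation}\label{eq.johnson}
\eta_m(Y_k)=\eta_m(\ker\eta_k)\qquad\text{for odd $k\ge3$ and all $m$.}
\end{equation}

\subsection{The torsion}

Let $\Lambda=\Z F$, with augmentation $\varepsilon$ and augmentation ideal $I$. Its completion is $R=\Z\langle\!\langle X_1,\dots,X_{2g}\rangle\!\rangle$, where $X_i=x_i-1$, with augmentation ideal $\hat I$. Both rings have the anti-involution given by $\bar x=x^{-1}$ for $x\in F$. We write $Q^*$ for the conjugate transpose of a matrix.

A \emph{necklace} is a word in the $X_i$ up to rotation. Let $C_n$ be the free abelian group on necklaces of length $n$, and let $w^r$ be the reverse of $w$. For $Q\in GL(R)$ put
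\[
\ld Q=\operatorname{tr}\log\bigl(Q\,\varepsilon(Q)^{-1}\bigr)\in\prod_{n\ge1}C_n\otimes\Q .
\]
This is a homomorphism, by the Baker--Campbell--Hausdorff formula, and $\ld Q^*=\overline{\ld Q}$. Let $K$ be its image, and let $K_n\subset K$ consist of the elements with no terms of degree less than $n$.

\begin{lemma}\label{lem.K}
\begin{enumerate}
\item[\rm(a)] $K_n=\ld(1+\hat I^n)$, the leading term gives $K_n/K_{n+1}\cong C_n$, and $K$ is complete.
\item[\rm(b)] If $Q\equiv1\bmod\hat I$ and $\ld Q\in K_n$, then after stabilization $Q$ is congruent modulo $\hat I^n$ to a product of elementary matrices over $\Lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Q$ be as in (b). Row reduction and Whitehead's lemma reduce it to a unit $u\in1+\hat I$. Suppose $u\in1+\hat I^j$ with $j<n$. The term of degree $j$ in $u$ vanishes in $C_j$, so it is a sum of expressions $ab-ba$ with $a,b$ nonconstant monomials. We remove these by multiplying $u$ by commutators of $1+a$ and $1+b$, which are stably elementary. By induction we reach $u\in1+\hat I^n$. Since $R/\hat I^n=\Lambda/I^n$, this proves (b) and the first statement of (a). The others follow.
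\end{proof}

The involution acts on $K_n/K_{n+1}=C_n$ by $w\mapsto(-1)^nw^r$. We identify $\ld(F)$ with $H$, so that $K=H\oplus K_2$.

Let $M\in\IC$ have bottom surface $\Sigma^-$. By Stallings' theorem, $F\subset R^\times$ extends canonically to $\pi_1(M)\to R^\times$, and the complex of left modules $C_*(M,\Sigma^-;R)$ is acyclic. Applying $\ld$ to its torsion gives
\[
\alpha(M)\in K/H=K_2 .
\]
Our convention is that a complex concentrated in degrees $2$ and $1$ has its boundary matrix as torsion. Up to conventions of sign and conjugation, $\alpha$ is the invariant of \cite{NSS3} taken modulo $H$. It is shown there that:
\begin{itemize}
\item[(T1)] $\alpha(MM')=\alpha(M)+M_*\alpha(M')$, where $M_*$ is induced by the $\eta_m(M)$;
\item[(T2)] $\alpha\bmod K_k$ is invariant under $\sim_k$;
\item[(T3)] $\alpha$ is invariant under surgery on two-loop claspers.
\end{itemize}
If $\alpha(M)\in K_k$, let $\alpha_k(M)\in C_k$ be its term of degree $k$. Put
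\[
P_k=(J_k,\alpha_k)(Y_k)\subset\D_k\oplus C_k .
\]
This lattice is spanned by the values on graphs of degree $k$, for which see \cite{L1,NSS3}.

\subsection{The classification}

Write $M\approx_kM'$ for the equivalence relation generated by $\sim_k$ and by surgery on two-loop claspers of any degree. By (C4), $\IC/{\approx_k}$ is a group, and the kernel of $\IC/{\approx_{k+1}}\to\IC/{\approx_k}$ is
\[
\bar\G_k=Y_k/{\approx_{k+1}} .
\]

\begin{theorem}\label{th.main}
Let $k\ge2$ and $M\in\IC$. Then $M\approx_kN$ if and only if
\begin{enumerate}
\item[\rm(a)] $\eta_k(M)=1$, $\beta(M)=0$ and $\alpha(M)\in K_k$, and
\item[\rm(b)] when $k$ is even, $(J_k(M),\alpha_k(M))\in P_k$.
\end{enumerate}
In particular, for odd $k$ the triple $(\eta_k,\ \beta,\ \alpha\bmod K_k)$ is a complete invariant of $\approx_k$.
\end{theorem}

Forgetting the torsion gives the statement about trees.

\begin{corollary}\label{cor.tree}
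For $k\ge2$ and $M\in\IC$ the following are equivalent.
\begin{enumerate}
\item $M$ is related to $N$ by $\sim_k$ and surgeries on claspers with a loop.
\item $M$ is related to $N$ by $\sim_k$ and homology bordisms.
\item $\eta_k(M)=1$, $\beta(M)=0$ and, when $k$ is even, $J_k(M)\in\D_k^t$.
\end{enumerate}
\end{corollary}

Let $\G_k^Y(\Hg)$ be the quotient of $Y_k$ by the relation generated by $\sim_{k+1}$ and homology bordism; this is the graded group studied in \cite{L1,CST2}. For a necklace $w$ of length $k$, let $O(w)\in\bar\G_k$ be the class of the \emph{wheel}, a circle with $k$ legs labeled by the letters of $w$. Let $\W_k$ be the subgroup generated by the wheels.

\begin{theorem}\label{th.graded}
For $k\ge2$ there is a split exact sequence of abelian groups
\[
0\to\W_k\to\bar\G_k\to\G_k^Y(\Hg)\to0 .
\]
If $k$ is even then $\G_k^Y(\Hg)\cong\D_k^t$, and if $k=2n-1$ then $\G_k^Y(\Hg)\cong\D_k\oplus(\Lie_{n+1}\otimes\Z/2)$. A complete set of relations in $\W_k$ is:
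\begin{enumerate}
\item[\rm(W1)] $O(w^r)=(-1)^kO(w)$;
\item[\rm(W2)] for $k=2n-1$, $O(a_1\cdots a_{n-1}a_na_{n-1}\cdots a_1)=O(b_1\cdots b_{n-1}b_nb_{n-1}\cdots b_1)$ whenever $a_1\cdots a_na_n\cdots a_1$ and $b_1\cdots b_nb_n\cdots b_1$ are the same necklace.
\end{enumerate}
\end{theorem}

\begin{remark}
The relations (W2) in which $b$ is the reverse of $a$ are those of \cite[Theorem~1.1]{NSS2}. In our quotient there are more. The first new one has degree $7$, with $a=X_1X_2X_2X_1$ and $b=X_2X_1X_1X_2$. For $k=3$ the theorem agrees with the computation of $Y_3/Y_4$ in \cite{NSS1}. The value of $\G_k^Y(\Hg)$ shows that the maps $a_{n+1}$ of \cite[Theorem~6]{CST2}, conjectured there to be injective, are zero.
\end{remark}

An invariant $f$ of $\IC$ with values in an abelian group has \emph{degree less than $k$} if $\sum_{G'\subset G}(-1)^{|G'|}f(M_{G'})=0$ for every family $G$ of disjoint claspers of total degree at least $k$. This is the usual notion of finite type, and $f$ need not be multiplicative.

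\begin{theorem}\label{th.fti}
Let $k\ge2$. Then $M\approx_kM'$ if and only if $f(M)=f(M')$ for every invariant $f$ of degree less than $k$ which is unchanged by surgery on two-loop claspers.
\end{theorem}

The next three sections prepare the proofs, which are given in Section~\ref{sec.proofs}.

\section{Norms}

Put $\nu(x)=x+\bar x$. Note that $\nu(H)=0$. Call a necklace $w$ \emph{symmetric} if $w^r=w$, and \emph{doubled} if $w=uu^r$ for some word $u$. A symmetric necklace of length $2n-1$ has the form $vX_iv^r$, with $v$ a word of length $n-1$. For $n\ge2$ we have
\begin{equation}\label{eq.double}
\nu\bigl(\ld(1+vX_i\bar v)\bigr)=\pm\,vX_iX_iv^r+\text{terms of degree}>2n,
\end{equation}
because $X_i+\bar X_i=X_i^2+\cdots$ and the nonlinear terms of the logarithm have degree at least $4n-2$.

\begin{proposition}\label{prop.norm}
Let $k\ge3$ be odd and $x\in K_2$. If $\nu(x)\in K_k$, then $x\equiv z-\bar z\bmod K_k$ for some $z\in K_2$. In particular $\nu(K_2)\cap K_k=\nu(K_k)$.
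\end{proposition}

The proposition rests on the following lemma. Its proof linearizes $K$, much as the logarithm of Oliver and Taylor does for $p$-groups \cite{Ol}.

\begin{lemma}\label{lem.norm}
\begin{enumerate}
\item[\rm(a)] If $x\in K_2$ and $\nu(x)=0$, then $x=z-\bar z$ for some $z\in K_2$.
\item[\rm(b)] If $j$ is even and $y\in\nu(K_2)\cap K_j$, then every symmetric necklace of length $j$ which is not doubled has an even coefficient in $y$.
\end{enumerate}
\end{lemma}

\begin{proof}
Call a necklace \emph{mixed} if it contains two different letters. The retractions $R\to\Z[[X_i]]$ split $K_2$ into $2g$ one-variable summands and a summand $K^{\rm mix}$ whose graded pieces are spanned by the mixed necklaces. The splitting respects the filtration and the involution, so we treat the summands separately.

\smallskip
\emph{One variable.} Here (b) is vacuous. Suppose $\nu(x)=0$ and $x$ has leading term $cX_i^j$. If $j$ is even then $c=0$. If $j$ is odd, then by \eqref{eq.double} the coefficient of $X_i^{j+1}$ in $\nu(x)$ is congruent to $c$ modulo $2$. So $c$ is even, and we can remove the leading term by subtracting some $z-\bar z$ with $z\in K_j$. Iteration proves (a).

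\smallskip
\emph{A linear model for $K^{\rm mix}$.} Let $C^{\rm mix}\subset\prod C_n$ be the group of series of mixed necklaces, with the involution induced from $R$. Put
\[
e^0_{i,a}=X_i(X_i+\bar X_i)^a,\qquad e^1_{i,a}=\overline{e^0_{i,a}}\qquad(a\ge0).
\]
Then $e^0_{i,a}$ has leading term $X_i^{2a+1}$, and $e^0_{i,a}+e^1_{i,a}$ has leading term $X_i^{2a+2}$.

A \emph{pattern} is a sequence $p=((i_t,a_t))_{t\in\Z/m}$ with $m\ge2$ and $i_t\ne i_{t+1}$ for all $t$. Put $d=\sum(2a_t+1)\ge m$. We identify vectors $\epsilon\in\{0,1\}^{\Z/m}$ with subsets of $\Z/m$, and define elements of $C^{\rm mix}$ by
\[
e_p^\epsilon=\prod_te^{\epsilon_t}_{i_t,a_t},\qquad f_{p,S}=\sum_{\epsilon\subset S}e_p^\epsilon\quad(S\subset\Z/m).
\]
The leading term of $f_{p,S}$ is the necklace of length $d+|S|$ whose $t$-th syllable is $X_{i_t}^{2a_t+2}$ for $t\in S$ and $X_{i_t}^{2a_t+1}$ otherwise. Each mixed necklace arises from exactly one pair $(p,S)$ up to rotation. So the $f_{p,S}$, taken up to rotation, form a topological basis of $C^{\rm mix}$ adapted to the filtration. The change from the $f_{p,S}$ to the $e_p^\epsilon$ is unitriangular, so the $e_p^\epsilon$, up to rotation, form a topological basis too.

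The involution permutes this second basis, by reversing $p$ and changing every $\epsilon_t$. It does so freely. Indeed, a reflection of $\Z/m$ either exchanges two adjacent positions, whose indices $i_t$ differ, or fixes a position, where $\epsilon_t$ is changed.

Define a continuous homomorphism $\lambda\colon C^{\rm mix}\to K^{\rm mix}$ by $\lambda(e_p^\epsilon)=\ld(1+e_p^\epsilon)$. It commutes with the involution, and
\[
\lambda(f_{p,S})=f_{p,S}-\tfrac12\sum_{\epsilon\subset S}(e_p^\epsilon)^2+\cdots .
\]
The correction has degree at least $2d\ge d+|S|$. Equality holds only if $d=m=|S|$, and then the correction has leading term $-2^{m-1}(X_{i_1}\cdots X_{i_m})^2$. This necklace belongs to a pair with $S=\emptyset$. Hence $\lambda$ preserves the filtration and induces on each graded piece a map $1+2\theta$ with $\theta^2=0$. It is therefore a filtered isomorphism which preserves leading terms modulo $2$, and it suffices to prove (a) and (b) in $C^{\rm mix}$. There (a) holds because the involution permutes a basis freely.

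\smallskip
\emph{Proof of \textup{(b)} in $C^{\rm mix}$.} Let $w$ be a symmetric necklace of even length $j$ which is not doubled, and let $(p,S)$ be its pair. Let $D$ be the stabilizer of $p$ in the dihedral group of order $2m$, and let $D_S\subset D$ be the stabilizer of $S$. Since $w$ is symmetric, $D_S$ contains a reflection. Moreover $D_S$ acts freely on $S$. For a reflection fixing $t\in S$ would give $w$ an axis through the middle of a syllable of even length, and then $w$ would be doubled.

Let $D$ act on $\{0,1\}^{\Z/m}$ by permuting coordinates, with reflections also changing every coordinate. Regard $\Z/2$-valued functions on this set as multilinear polynomials in the $\epsilon_t$, and put $\epsilon_S=\prod_{t\in S}\epsilon_t$. Choose a set $S_0$ of representatives for $S/D_S$, and define
\[
\psi=\prod_{\gamma\in D_S}\gamma\cdot\epsilon_{S_0},\qquad\varphi=\sum_{\gamma\in D/D_S}\gamma\cdot\psi .
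\]
The function $\psi$ is $D_S$-invariant, with top term $\epsilon_S$. So $\varphi$ is $D$-invariant of degree $|S|$, and its top part is the sum of the $\epsilon_{S'}$ over the distinct images $S'$ of $S$ under rotations in $D$.

By invariance, $e_p^\epsilon\mapsto\varphi(\epsilon)$ defines a homomorphism $C^{\rm mix}\to\Z/2$, zero on the other patterns, which kills the image of $\nu$. Its value on $f_{p,S'}$ is $\sum_{\epsilon\subset S'}\varphi(\epsilon)$, the coefficient of $\epsilon_{S'}$ in $\varphi$. On series with no terms of degree less than $j$ it is therefore the coefficient of $w$ modulo $2$. This proves (b).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop.norm}]
Let $y\in\nu(K_2)\cap K_j$ with $j\ge k$, and let $y_j$ be its term of degree $j$. If $j$ is odd then $y_j^r=-y_j$, so $y_j=c-c^r$ is the leading term of an element of $\nu(K_j)$. If $j$ is even then $j>k$. By Lemma~\ref{lem.norm}(b), $y_j$ is a sum of terms $c+c^r$ and doubled necklaces, so by \eqref{eq.double} it is the leading term of an element of $\nu(K_{j-1})$. Successive approximation now gives $x'\in K_k$ with $\nu(x')=\nu(x)$. Apply Lemma~\ref{lem.norm}(a) to $x-x'$.
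\end{proof}

\begin{corollary}\label{cor.wheel}
For $k\ge2$, the kernel of the epimorphism $C_k\to\nu(K_k)/\nu(K_{k+1})$ induced by $\nu$ is generated by the relations \textup{(W1)} and \textup{(W2)}.
\end{corollary}

\begin{proof}
The relations (W1) hold because $\nu(z-\bar z)=0$. An element $c$ of the kernel satisfies $c+(-1)^kc^r=0$. For even $k$ it is therefore a consequence of (W1).

For odd $k$ it is, modulo (W1), a sum of symmetric necklaces $vX_iv^r$, each of order dividing $2$. If such a sum is in the kernel, then by \eqref{eq.double} the sum of the necklaces $vX_iX_iv^r$ has the form $c'+c'^r$. The converse holds by Proposition~\ref{prop.norm} for $k+2$. This condition says that each doubled necklace occurs an even number of times, which gives (W2).
\end{proof}

\section{Null claspers}

Fix $k\ge2$. A framed knot in $N$ is \emph{null} if it is null-homotopic and its framing is even. A tree in $N$ is \emph{null} if at least three of its leaves are null. This is a variant of the null claspers of Garoufalidis and Rozansky \cite{GR}.

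\begin{proposition}\label{prop.null}
If $G\subset N$ is a forest of null trees, then $N_G\approx_kN$.
\end{proposition}

We will simplify leaves as in \cite{GGP}. The point is that the error terms in (C3) are again null. We obtain this from the projection argument familiar for Brunnian links.

\begin{lemma}\label{lem.track}
Let $S$ be a disk with holes, and let $V=S\times[0,1]$ be embedded in $N$. Let $G,G'$ be forests in $V$ with $V_G\sim_eV_{G'}$, where $e\ge2$. Suppose that $Z_1,Z_2,Z_3$ are disjoint sets of holes such that
\begin{enumerate}
\item[\rm(i)] the boundary of each of these holes, framed by $S$, is null in $N$;
\item[\rm(ii)] for each $i$, filling the holes in $Z_i$ makes $V_G$ and $V_{G'}$ diffeomorphic relative to the boundary.
\end{enumerate}
Then $V_G\sim_kV_{G'\cup G''}$, where $G''$ is a forest of null trees of degree at least $e$.
\end{lemma}

\begin{proof}
In the group of (C4) for $S$, put $\gamma=V_{G'}^{-1}V_G\in Y_e$. Filling the holes in $Z_i$, and then restoring them by boundary sum with a product, defines an endomorphism $p_i$ of this group. By (ii), $p_i(\gamma)=1$.

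On $Y_e/Y_{e+1}$ the map $p_i$ kills the graphs with a label in $Z_i$ and fixes the others. The class of $\gamma$ equals its image under $(1-p_1)(1-p_2)(1-p_3)$, so it is a sum of graphs which have a label in each $Z_i$. Realize these graphs by claspers in separate layers, and let $\gamma_1$ be the result of surgery. By (C1) we have $p_i(\gamma_1)=1$. Thus $\gamma_1^{-1}\gamma\in Y_{e+1}$ is again killed by each $p_i$, and we can continue until we reach degree $k$. Finally we cut edges to turn all the new claspers into trees. They are null by (i).
\end{proof}

\begin{lemma}\label{lem.moves}
Let $T$ be a tree of degree $d$ in a forest $G\subset N$ of null trees. Let $G'$ be obtained from $G$ by one of the following moves:
\begin{enumerate}
\item[\rm(a)] a crossing change between $T$ and another tree $T'$;
\item[\rm(b)] passing an edge of $T$ through a leaf of $T$;
\item[\rm(c)] splitting a leaf $\ell$ of $T$ into $\ell_1,\ell_2$, which are required to be null if $\ell$ is.
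\end{enumerate}
Then $N_G\sim_kN_{G'\cup G''}$, where $G''$ consists of null trees of degree greater than $d$. In case \textup{(a)} their degrees also exceed that of $T'$.
\end{lemma}

\begin{proof}
A tree clasper is a disk with one hole for each leaf. We enlarge this surface to a disk with holes $S$, take for $V$ a thickening of $S$ which misses the rest of $G$, and apply (C3) and Lemma~\ref{lem.track}.

In (a), let $S$ be the union of $T$, $T'$ and a band along the arc which guides the crossing change. At least four null leaves take no part in the crossing. Filling the hole of one of them deletes its tree, by (C1), and the two positions of the other tree are then isotopic. Three of these holes serve as the $Z_i$.

In (b), the edge slides along a meridian of the leaf. Let $S$ be $T$ joined by a band to an annulus along this meridian, and use the holes of three null leaves.

In (c), let $S$ be $T$ with $\ell$ replaced by the pair of pants bounded by $\ell,\ell_1,\ell_2$. If $\ell$ is not null, use three null leaves. Otherwise use $Z_1=\{\ell_1,\ell_2\}$ and two other null leaves. In (b) and (c), each filling deletes all the trees in $V$.
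\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop.null}]
Call a forest $G$ \emph{negligible} if $N_G\approx_kN$. We show by downward induction on $d$ that every forest of null trees of degree at least $d$ is negligible. This is clear for $d=k$. Assume it for $d+1$.

\smallskip
\emph{Step 1. Such a forest is negligible if each of its trees of degree $d$ is negligible by itself.}

Let $T$ be one of these trees, and project the forest generically to $\Sigma$. Let $c_j$ be the number of crossings at which another tree of degree $j$ passes over $T$. Trees of degree at least $k$ are discarded. Changing one of these crossings by Lemma~\ref{lem.moves}(a) lowers $c_j$ and adds only trees of degree greater than $j$. So it lowers $(c_d,\dots,c_{k-1})$ lexicographically. After finitely many changes $T$ can be lifted above all the other trees. Then $N_G\sim_kN_{G_1}N_T$, where the trees of degree $d$ in $G_1$ are, individually, those of $G$ other than $T$. Repeating this leaves a forest to which the induction hypothesis applies.

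\smallskip
\emph{Step 2. A single null tree $T$ of degree $d$ is negligible.}

By Step 1 and Lemma~\ref{lem.moves}, $T$ is negligible if the tree obtained from it by a move (b) is, or if both trees obtained by a move (c) are. If $T$ has two Hopf pairs, it is a two-loop clasper by (C1). So we may assume that $T$ has at most one Hopf pair, and that null trees of degree $d$ with more Hopf pairs than $T$ are negligible.

There is a null leaf $\ell$ which is not in a Hopf pair. A generic null-homotopy of $\ell$ avoids the nodes and a small ball around the Hopf pair, if there is one. It turns $\ell$ into a small unknot by crossing changes with $\ell$ itself, with edges, and with other leaves. The framing stays even, and further self-crossing changes make it zero. We end with a tree which has a trivial leaf.

Each crossing change is a band sum with a small $0$-framed meridian $\mu$ of the strand being crossed. By move (c), it suffices to show that the tree $T_\mu$, with $\mu$ in place of the leaf, is negligible. There are three cases.

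If the strand belongs to the leaf itself, then $\mu$ is a trivial leaf of $T_\mu$.

If the strand is an edge, a move (b) makes $\mu$ trivial.

Suppose the strand belongs to another leaf $\ell'$. Split $\ell'$ into a small meridian $\mu'$ of $\mu$ and a leaf $\ell''$ which no longer passes through $\mu$. If $\ell'$ is null then so is $\ell''$, so this is a move (c). In the tree with $\ell''$, the leaf $\mu$ is trivial. The tree with $\mu'$ is null and has the additional Hopf pair $\mu,\mu'$. Both are negligible.
\end{proof}

\section{Surgery presentations}

\subsection{Linking matrices}

Let $A_0$ denote a block sum of copies of $\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$. Call an oriented framed link $L\subset N$ \emph{admissible} if its components are null-homotopic and its linking matrix is $A_0$. Choose lifts $\tilde L_i$ to the universal cover of $N$, which is contractible, and put
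\[
A(L)_{ij}=\sum_{x\in F}\operatorname{lk}(\tilde L_i,x\tilde L_j)\,x\in\Lambda,
\]
using the framing when $i=j$ and $x=1$. This matrix is hermitian and $\varepsilon(A(L))=A_0$. Since $F$ has no element of order $2$, it follows that $A(L)=A_0+B+B^*$ for some $B$ with entries in $I$.

Handle slides and changes of lifts replace $A(L)$ by $EA(L)E^*$, where $E$ can be any product of elementary matrices over $\Lambda$ and diagonal matrices with entries in $F$. Adding a small $0$-framed Hopf link adds a block to $A_0$. None of these operations changes $N_L$.

\begin{lemma}\label{lem.torsion}
If $L$ is admissible, then $N_L\in\IC$, $\eta_m(N_L)=1$ for all $m$, and $\alpha(N_L)=\ld A(L)$ in $K/H$.
\end{lemma}

\begin{proof}
The first statement holds because $A_0$ is unimodular. The trace $W$ of the surgery has $\pi_1(W)=F$, which gives the second. By the exact sequence of the triple $(W,N_L,\Sigma^-)$, the complex $C_*(N_L,\Sigma^-;R)$ is simply equivalent to the complex $C_2(W,N;R)\to C_2(W,N_L;R)$ placed in degrees $2$ and $1$. Its boundary matrix is $A(L)$.
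\end{proof}

Write $A\equiv_kA'$ if $A-A'=B+B^*$ for some $B$ with entries in $I^k$.

\begin{lemma}\label{lem.realize}
If $L$ is admissible and $A'\equiv_kA(L)$, there is an admissible $L'$ with $A(L')=A'$ and $N_{L'}\sim_kN_L$.
\end{lemma}

\begin{proof}
We may assume that $B$ has a single nonzero entry $u=\pm(y_1-1)\cdots(y_k-1)$, in position $(i,j)$, with $y_t\in F$. Take a tree of degree $k$ in $N-L$ whose root is a meridian of $L_i$ and whose commutator knot $c$ represents
\[
[y_1,[y_2,\dots,[y_k,\mu_j^{\pm1}]\dots]],
\]
where the last leaf $\mu_j$ is a meridian of $L_j$. By (C2), surgery on it replaces $L_i$ by a band sum with $c$. The lift of $c$ is homologous to $u\tilde\mu_j$ in the complement of the lifted link. Also $c$ is a $0$-framed unknot in $N$, since $\mu_j$ is trivial when $L$ is ignored. So the linking matrix changes by $B+B^*$.
\end{proof}

\begin{lemma}\label{lem.delta}
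If $L$ is admissible and $A(L)=A_0$, then $N_L\approx_kN$ for every $k\ge2$.
\end{lemma}

\begin{proof}
A \emph{delta move} is a surgery on a tree of degree $1$ whose leaves are meridians of the link. We first recall why $A(L)$ determines $L$ up to delta moves. This is the equivariant form of the theorem of Murakami and Nakanishi \cite{MN}.

A homotopy respecting the lifts presents $L$ as a trivial link in a ball, with clasps inserted along disjoint arcs. Each arc has a sign and a type $(i,j,x)\sim(j,i,x^{-1})$, which records the components at its ends and its homotopy class. Up to delta moves we may pass an arc through the link or through any arc, slide its ends past other ends, give it a full twist, and cancel parallel arcs of opposite sign \cite[Section~4]{H}. An arc of type $(i,i,1)$ can thus be made local and removed. So $L$ is determined by its framings and the signed numbers of arcs of the other types. All of these can be read off from $A(L)$.

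Now let $L_0$ be a split union of $0$-framed Hopf links in a ball, with $A(L_0)=A_0$. By the above and \cite[Theorem~3.17]{H}, $L$ is obtained from $L_0$ by surgery on a forest $G$ of trees of degree $1$ whose leaves are meridians of $L_0$. Surgery on $L_0$ turns the ball into a ball again. The leaves of $G$ lie in this ball, and their framings are still zero because $A_0^{-1}$ has zero diagonal. Hence $N_L$ is obtained from $N$ by surgery on a forest of null trees, and Proposition~\ref{prop.null} applies.
\end{proof}

\begin{proposition}\label{prop.link}
Let $L$ be admissible and $k\ge2$.
\begin{enumerate}
\item[\rm(a)] $\alpha(N_L)\in\nu(K_2)+K_k$.
\item[\rm(b)] If $k$ is odd and $\alpha(N_L)\in K_k$, then $N_L\approx_kN$.
\end{enumerate}
\end{proposition}

\begin{proof}
We may assume $L$ is nonempty. Put $A=A(L)$. We begin with Wall's argument for lifting quadratic forms \cite{W}. If $B$ has entries in $I^j$, then
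\[
(1-BA_0)(A_0+B+B^*)(1-BA_0)^*\equiv_{2j}A_0 ,
\]
since $A_0^2=1$ and $A_0$ has the form $q+q^*$. By iteration there is a matrix $Q\equiv1\bmod I$ over $\Lambda$ with $QAQ^*\equiv_kA_0$. It is invertible over $R$. Write $\ld Q=\ld y+x$, with $y\in F$ and $x\in K_2$. By Lemma~\ref{lem.torsion}, $\alpha(N_L)+\nu(x)\in K_k$, which proves (a).

In case (b), Proposition~\ref{prop.norm} gives $u\in1+\hat I$ with $x\equiv\ld u-\overline{\ld u}\bmod K_k$. Put
\[
U=\operatorname{diag}(u^{-1},\bar u,1,\dots,1),\qquad\Delta=\operatorname{diag}(y,1,\dots,1).
\]
Then $\ld(UQ\Delta^{-1})\in K_k$. After adding Hopf links to $L$, Lemma~\ref{lem.K}(b) gives a product $E$ of elementary matrices over $\Lambda$ with $E\Delta\equiv UQ\bmod\hat I^k$.

Let $U'$ be a diagonal matrix over $\Lambda$ congruent to $U$ modulo $\hat I^k$. Then $U'A_0U'^*\equiv_kA_0$. Since $A$ has the form $q+q^*$, the $\equiv_k$-class of $TAT^*$ depends only on $T$ modulo $I^k$. Therefore
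\[
(E\Delta)A(E\Delta)^*\equiv_kU'QAQ^*U'^*\equiv_kA_0 .
\]
We realize $E\Delta$ by handle slides and a change of lift, and apply Lemmas~\ref{lem.realize} and~\ref{lem.delta}.
\end{proof}

\subsection{Spin bordism}

\begin{proposition}\label{prop.bordism}
Let $k\ge2$. If $M\in Y_2$ and $\eta_{2k+3}(M)=1$, then $M\sim_kN_L$ for some admissible link $L$.
\end{proposition}

\begin{proof}
Let $\hat M=M\cup_\partial(-N)$, with any spin structure. The hypothesis on $\eta_{2k+3}$ gives a homomorphism $\pi_1(\hat M)\to F/F_{2k+4}$ extending the projection on $\pi_1(N)$. We claim that the class $\xi$ of $\hat M$ in $\Omega_3^{\rm spin}(F/F_{k+1})$ is zero.

In the Atiyah--Hirzebruch spectral sequence, the terms contributing to $\Omega_3^{\rm spin}$ are $H_3(\,\cdot\,;\Z)$, $H_2(\,\cdot\,;\Z/2)$ and $H_1(\,\cdot\,;\Z/2)$. By Igusa and Orr \cite{IO}, the map $H_3(F/F_{2j})\to H_3(F/F_j)$ is zero for $j\ge2$. So over $F/F_{k+2}$ the class of $\hat M$ comes from the $2$-skeleton. By Hopf's formula, and since $H$ is torsion-free, the map $H_2(F/F_{k+2};\Z/2)\to H_2(F/F_{k+1};\Z/2)$ is zero. So $\xi$ comes from the $1$-skeleton, that is, from some
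\[
h\in\Omega_3^{\rm spin}\Bigl(\bigvee_{2g}S^1\Bigr)=H\otimes\Z/2 .
\]
The generators of this group are $3$-tori with the Lie spin structure, projected to the circles.

For $y\in H^1(F/F_{k+1};\Z/2)$, the change in the Rochlin invariant when the spin structure is shifted by $y$ is a homomorphism $\Omega_3^{\rm spin}(F/F_{k+1})\to\Z/16$. Indeed, both spin structures extend over any null-bordism. The Rochlin invariant of the $3$-torus is $8$ for the Lie structure and $0$ for the others, so this homomorphism takes the value $8y(h)$ on $\xi$. But $\hat M$ is $Y_2$-equivalent to a connected sum of copies of $S^1\times S^2$, and so all its Rochlin invariants vanish \cite{Ma1}. Hence $h=0$, which proves the claim.

We obtain a connected spin bordism $W$ from $N$ to $M$, relative to the boundary, over $F/F_{k+1}$. Its signature is divisible by $16$, and we make it zero by connected sum with $K3$ surfaces of suitable orientation. Give $W$ a handle decomposition without $0$- or $4$-handles. Each $1$-handle is traversed once by a circle which is trivial in $F/F_{k+1}$, and spin surgery on this circle replaces the $1$-handle by a $2$-handle. The $3$-handles are removed dually. Thus $M=N_L$, where the components of $L$ lie in $F_{k+1}$.

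The linking matrix of $L$ is even and has signature zero. It is unimodular because $H_1(M)\cong H$. After handle slides and changes of orientation it is therefore $A_0$.

Finally, the class of each component of $L$ is a product of commutators of length $k+1$ and their inverses. By (C2), we can cancel these one at a time by surgeries on trees of degree $k$ rooted at meridians of $L$. The commutator knots are $0$-framed and null-homologous in $N-L$, so the linking matrix does not change. The resulting link is admissible.
\end{proof}

\section{Proofs of the theorems}\label{sec.proofs}

\subsection{Classification}

\begin{proof}[Proof of Theorem~\ref{th.main}]
The invariants in (a) are preserved by $\approx_k$. If $M\approx_kN$, then $M\approx_{k+1}M_1$ for some $M_1\in Y_k$, which gives (b).

Conversely, let $k$ be odd and assume (a). Then $M\in Y_2$. Multiplying $M$ by an element of $Y_k$ affects neither (a) nor the conclusion, so by \eqref{eq.johnson} we may assume $\eta_{2k+3}(M)=1$. Proposition~\ref{prop.bordism} gives $M\sim_kN_L$ with $L$ admissible. By (T2) we have $\alpha(N_L)\in K_k$, and so $N_L\approx_kN$ by Proposition~\ref{prop.link}(b).

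If $k$ is even and (a) and (b) hold, we multiply $M$ by an element of $Y_k$ so as to kill $J_k$ and $\alpha_k$. Then we apply the odd case to $k+1$.

For the last statement, note that by (T1) the triple is a homomorphism from the group $\IC/{\approx_k}$ to a semidirect product. We have shown that its kernel is trivial.
\end{proof}

We need the torsion of a wheel. Let $w$ be a word of length $j\ge2$ in the $X_i$. Apply the construction of Lemma~\ref{lem.realize} to a single Hopf link, with $u=\pm w$ in position $(1,2)$. Surgery on the Hopf link turns the two end leaves of the tree into a Hopf pair, so we obtain a wheel $\pm O(w)$. By Lemma~\ref{lem.torsion}, all the $\eta_m$ are trivial on it and its torsion is $\nu(\ld(1\pm w))$; compare \cite{NSS3}. By (T1), $\alpha$ is additive on products of these wheels. Hence:

\begin{itemize}
\item[($*$)] For $j\ge2$ and any $m$, every element of $\nu(K_j)$ is, modulo $K_m$, the torsion of a product of wheels of degree at least $j$.
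\end{itemize}

\begin{proof}[Proof of Corollary~\ref{cor.tree}]
That (1) implies (2) is \cite[Theorem~2]{L1}. If (2) holds, then $\beta(M)=0$ and $\eta_m(M)\in\eta_m(Y_k)$ for all $m$, which gives (3).

Assume (3). As before, the even case reduces to the odd case, and for odd $k$ we may assume $\eta_{2k+3}(M)=1$. By Propositions~\ref{prop.bordism} and~\ref{prop.link}(a), $\alpha(M)\in\nu(K_2)+K_k$. By ($*$) we can multiply $M$ by wheels so that $\alpha(M)\in K_k$. Now Theorem~\ref{th.main} gives (1).
\end{proof}

\subsection{The graded groups}

\begin{proof}[Proof of Theorem~\ref{th.graded}]
We first compute $\G_k^Y(\Hg)$. If $k$ is even, then $J_k$ is injective on it by Corollary~\ref{cor.tree}. If $k=2n-1$, then $J_k$ maps it onto the free group $\D_k$. The kernel is mapped by $J_{k+1}$ to $\D_{2n}/\D_{2n}^t\cong\Lie_{n+1}\otimes\Z/2$, surjectively by (J2) and injectively by Corollary~\ref{cor.tree}.

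Next we prove exactness. Wheels vanish in $\G_k^Y(\Hg)$. By (C4) and IHX, $\bar\G_k$ is generated by $\W_k$ and the image of $\mathcal A_k^t$. For even $k$, (J1) therefore shows that
\begin{equation}\label{eq.even}
\W_k=\ker(J_k\colon\bar\G_k\to\D_k),
\end{equation}
and exactness follows.

Let $k$ be odd, put $m=k+2$, and suppose $M\in Y_k$ is trivial in $\G_k^Y(\Hg)$. After multiplying by an element of $Y_{k+1}$, we may assume $\eta_{2m+3}(M)=1$. By Propositions~\ref{prop.bordism}, \ref{prop.link}(a) and~\ref{prop.norm},
\[
\alpha(M)\in(\nu(K_2)+K_m)\cap K_k=\nu(K_k)+K_m .
\]
By ($*$) and Theorem~\ref{th.main}, $M$ is $\approx_m$-equivalent to a product of wheels of degree at least $k$. So its class lies in $\W_k$.

The sequence splits, because every torsion element of $\G_k^Y(\Hg)$ comes from the kernel of $\mathcal A_k^t\to\D_k$, and so by (J1) it has a lift to $\bar\G_k$ of order at most $2$.

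It remains to present $\W_k$. For $c\in C_k$, let $M(c)$ be the corresponding product of wheels. Then $\alpha(M(c))=\nu(\tilde c)$ for a lift $\tilde c\in K_k$ of $c$. By Corollary~\ref{cor.wheel}, it suffices to show that
\[
M(c)\approx_{k+1}N\iff\nu(\tilde c)\in\nu(K_{k+1}).
\]
Suppose the right side holds. By ($*$) we can multiply $M(c)$ by wheels of higher degree so that its torsion lies in $K_{k+2}$, and Theorem~\ref{th.main} gives the left side.

Suppose the left side holds. If $k$ is even, then $c+c^r=\alpha_k(M(c))=0$, so $c$ is a consequence of (W1). If $k$ is odd, then $M(c)$ defines an element of $\bar\G_{k+1}$ killed by $J_{k+1}$. By \eqref{eq.even}, $M(c)\approx_{k+2}M(c')$ for some $c'\in C_{k+1}$. Hence $\nu(\tilde c-\tilde c')\in K_{k+2}$, and by Proposition~\ref{prop.norm} this element lies in $\nu(K_{k+2})$. In both cases the right side holds.
\end{proof}

\subsection{Finite-type invariants}

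We use the reduction to dimension subgroups due to Habiro \cite{H} and Massuyeau \cite{Ma2}. It says that, in the group ring of $\IC/{\sim_{k+1}}$, the alternating sums of total degree at least $k$ span the same ideal as the products
\begin{equation}\label{eq.products}
(M_1-1)\cdots(M_s-1),\qquad M_i\in Y_{k_i},\quad k_1+\dots+k_s\ge k .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{th.fti}]
An invariant of degree less than $k$ is preserved by $\sim_k$, which gives one implication.

For the other, let $\Gamma$ be the image of $\IC$ under the homomorphism $(\eta_{k+1},\ \alpha\bmod K_{k+1})$. Let $\Phi\subset\Z\Gamma$ be the ideal spanned by the images of the products \eqref{eq.products}. The map $\IC\to\Z\Gamma/\Phi$ and the homomorphism $\beta$ have degree less than $k$, and they are unchanged by two-loop claspers. So by Theorem~\ref{th.main} it suffices to show the following: if $\gamma\in\Gamma$ and $\gamma-1\in\Phi$, then $\eta_k(\gamma)=1$, $\alpha(\gamma)\in K_k$ and $(J_k,\alpha_k)(\gamma)\in P_k$.

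For $j\le k+1$, let $\Gamma_j\subset\Gamma$ be defined by $\eta_j=1$ and $\alpha\in K_j$. An element of $\ker\eta_i$ acts trivially on $K_j/K_{i+j}$, so $[\Gamma_i,\Gamma_j]\subset\Gamma_{i+j}$. The associated graded Lie ring $\mathfrak g$ is torsion-free, since $\mathfrak g_j\subset\D_j\oplus C_j$. By (C4), $P=\bigoplus_{j\le k}P_j$ is a Lie subring of $\mathfrak g$. By Quillen's theorem, in the form given in \cite{Ma2}, the graded ring of $\Q\Gamma$ for the filtration induced by the $\Gamma_j$ is the enveloping algebra $U(\mathfrak g\otimes\Q)$.

Now $\Phi$ lies in the $k$-th term of this filtration, and its image in degree $k$ lies in the subring generated by $P$. Since $\mathfrak g$ injects into the enveloping algebra, it follows that $\gamma\in\Gamma_k$. Its class in $\mathfrak g_k$ is then an integral combination of ordered monomials in a basis of $P$. By the Poincar\'e--Birkhoff--Witt theorem only monomials of length one occur. Thus the class lies in $P_k$, as required.
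\end{proof}

The two-loop claspers cannot be omitted from Theorem~\ref{th.main} when $k\ge3$, since they change the Casson invariant. Our argument also does not control their degrees.

\begin{question}
Is the kernel of $Y_k/Y_{k+1}\to\bar\G_k$ generated by two-loop claspers of degree exactly $k$?
\end{question}

\begin{question}
Does Theorem~\ref{th.fti} hold modulo claspers with at least three loops?
\end{question}

\end{document}
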